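\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\ve}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\BB}{\mathcal B}
\newcommand{\YY}{\mathcal Y}
\newcommand{\II}{\mathcal I}
\newcommand{\tF}{\widetilde F}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Dilated sequences along unipotent orbits]{Equidistribution of dilated
sequences along unipotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Weyl, the dilates $\alpha t_n$ of an arbitrary increasing
sequence of integers are equidistributed modulo one for almost all $\alpha$.
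We study the same question with the circle replaced by a prescribed orbit of a
unipotent flow on $\Gamma\backslash G$, where $G$ is semisimple. We prove that
every dense orbit, sampled at the times $\alpha t_n$, is equidistributed in
measure with respect to $\alpha$. If the orbit itself equidistributes at a
polynomial rate, the result holds for almost all $\alpha$, with a power saving.
For the horocycle flow on an arbitrary hyperbolic surface of finite area we give
a complete answer: Weyl's theorem holds for the orbit of a point if and only if
the point satisfies a Brjuno condition. In particular it holds for every orbit on
a compact surface, and on the modular surface it characterizes the Brjuno numbers.
\end{abstract}

\maketitle

\section{Introduction}

Ratner's theorems \cite{R2} describe the distribution of every unipotent orbit in
a homogeneous space of finite volume. Far less is understood when the orbit is
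observed only at a sparse set of times. Shah \cite{Sh} and Margulis \cite{Ma}
conjectured that every non-periodic horocycle orbit remains equidistributed at
polynomial times and at prime times. These conjectures correspond to theorems of
Weyl and Vinogradov on the circle, and both are open. There is a third classical
theorem on the circle, which needs no information on the times at all. Let us call
a real sequence $(t_n)$ \emph{separated} if $t_1>0$ and $t_{n+1}-t_n\geq1$ for all
$n$.

\begin{theorem}[Weyl \cite{W}]\label{WEYL}
For every separated sequence $(t_n)$, the sequence $(\alpha t_n)$ is
equidistributed modulo one for almost all $\alpha\in\R$.
\end{theorem}

This paper determines to what extent Theorem \ref{WEYL} survives when the circle
is replaced by a \emph{given} unipotent orbit. To our knowledge this was open even
for horocycle flows on compact surfaces, although we have not seen the question
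recorded in this generality. The difficulty is that $\alpha$ only changes the
speed. We never leave the orbit, so there is no average over the ambient space to
which mixing could be applied.

Earlier results are of two kinds. For a prescribed horocycle orbit one can treat
special, rather dense, sequences. Equidistribution is known along $n^{1+\gamma}$
for small $\gamma$ \cite{V,TV,FFT,St2} and, for certain arithmetic lattices, along
products of two primes \cite{FKR}; see also \cite{SU,St1} for non-concentration
along the primes. For sparser sequences one lets the orbit vary. Bourgain's
ergodic theorem \cite{Bo} covers polynomial times for almost every starting point,
Katz \cite{Ka} bounds the dimension of the exceptional points, and Khalil
\cite{Kh} treats exponentially growing times for every base point and almost every
direction.

We now fix the setting. Let $G$ be a connected semisimple Lie group with trivial
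centre and no compact factors, let $\Gamma$ be an irreducible lattice, and let
$u(t)$ be a non-trivial unipotent one-parameter subgroup. It acts on
$X=\Gamma\backslash G$ from the right. We write $\av f$ for the mean of $f$ with
respect to the invariant probability measure on $X$, and
$\|f\|_*=\sup|f|+\mathrm{Lip}(f)$, where the metric comes from a left invariant
Riemannian metric on $G$. The discrepancy of the continuous orbit of $x\in X$ is
\[
\Delta(x,T)=\sup_{\|f\|_*\leq1}\Bigl|\frac1T\int_0^Tf(xu(t))\,dt-\av f\Bigr| .
\]
By \cite{R2}, $\Delta(x,T)\to0$ whenever the orbit is dense. Our first result
transfers any such information to all separated sequences.

\begin{theorem}\label{GENERAL}
There is $\delta=\delta(G,\Gamma,u)>0$ such that for every $x\in X$, every
separated sequence $(t_n)$ and every bounded Lipschitz function $f$,
\begin{equation}\label{MEANBOUND}
\int_1^2\Bigl|\frac1N\sum_{n=1}^Nf(xu(\alpha t_n))-\av f\Bigr|\,d\alpha
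\ll_x\|f\|_*\Bigl(\frac1N+\sup_{T\geq\sqrt N}\Delta(x,T)\Bigr)^{\delta}.
\end{equation}
If $\Delta(x,T)=O(T^{-\sigma})$ for some $\sigma>0$, then there is
$\eta=\eta(G,\Gamma,u,\sigma)>0$ such that for almost all $\alpha>0$,
\begin{equation}\label{POWERSAVING}
\frac1N\sum_{n=1}^Nf(xu(\alpha t_n))=\av f+O_{\alpha}(N^{-\eta}).
\end{equation}
\end{theorem}

\begin{remark}
For every dense orbit, \eqref{MEANBOUND} gives equidistribution in measure with
respect to $\alpha$. In particular $\{xu(\alpha t_n)\}$ is dense in $X$ for almost
all $\alpha$. The hypothesis of \eqref{POWERSAVING} holds for every horocycle
orbit on a compact surface \cite{Bu}, and for Diophantine points on a surface with
cusps \cite{Str}. For non-horospherical flows it is the subject of effective
versions of Ratner's theorem such as \cite{LMW}.
\end{remark}

One might expect the almost everywhere statement to hold, without a rate, for all
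dense orbits. This is false, and for horocycle flows we can say exactly when it
holds. Let
\[
G=\PSL(2,\R),\qquad u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
For each cusp of $\Gamma$ choose $\sigma_j\in G$ which takes it to $\infty$ and
conjugates its stabilizer to $u(\Z)$. For $x=\Gamma g$, let $V(x)$ be the set of
bottom rows $(c,d)$, taken up to sign, of the matrices $\sigma_j\gamma g$ with
$\gamma\in\Gamma$. We call $(c,d)\in V(x)$ \emph{principal} if $|c|\leq1$ and
$|cd|\leq1$, and define
\[
\BB(x)=\sum_{(c,d)\ \mathrm{principal}}\frac{\log(2/|c|)}{1+|d|}\in[0,\infty].
\]
Thus $\BB(x)=0$ if $X$ is compact. The orbit of $x$ is periodic precisely when
some vector in $V(x)$ has $c=0$, and then $\BB(x)=\infty$. Our main result is the
following dichotomy.

\begin{theorem}\label{BRJUNO}
Let $\Gamma$ be any lattice in $\PSL(2,\R)$ and let $x\in X$.
\begin{enumerate}
\item[(i)] If $\BB(x)<\infty$, then for every separated sequence $(t_n)$ the
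points $xu(\alpha t_n)$ are equidistributed in $X$ for almost all $\alpha\in\R$.
\item[(ii)] If $\BB(x)=\infty$ and $x$ is not periodic, then there are a strictly
increasing sequence of positive integers $(t_n)$ and a sign $\pm$ such that, for
\emph{every} $\alpha$ with $\pm\alpha>0$, the measures
$\frac1N\sum_{n\leq N}\delta_{xu(\alpha t_n)}$ tend vaguely to zero along a
subsequence.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{MODULAR}
Let $\Gamma=\PSL(2,\Z)$ and $x=\Gamma g$. Suppose that $\xi=g(\infty)$ is
irrational, with convergents $p_j/q_j$. The points $xu(\alpha t_n)$ are
equidistributed for every separated sequence and almost all $\alpha$ if and only
if $\xi$ is a Brjuno number, that is, $\sum_jq_j^{-1}\log q_{j+1}<\infty$.
\end{corollary}

The sequences in Theorem \ref{BRJUNO}(ii) consist of long runs of consecutive
integers. If such clustering is excluded, no Diophantine condition is needed. We
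call a separated sequence \emph{regular} if there is $\sigma>0$ such that
\begin{equation}\label{REGULAR}
\#\{n\leq N: T\leq t_n\leq(1+\eta)T\}\ll\eta^\sigma N+N^{1-\sigma}
\end{equation}
for all $N\geq1$, $T>0$ and $0<\eta\leq1$. This covers all sequences with
$t_{n+1}/t_n\geq1+c/n$, and also the primes, by the Brun--Titchmarsh inequality.

\begin{theorem}\label{REG}
Let $\Gamma$ be any lattice in $\PSL(2,\R)$. For every non-periodic $x$ and every
regular sequence $(t_n)$, the points $xu(\alpha t_n)$ are equidistributed in $X$
for almost all $\alpha\in\R$.
\end{theorem}

\begin{remark}
In particular the conjectures of Shah and Margulis hold, on each non-periodic
orbit, for almost every time step. We prove nothing about the step $\alpha=1$. For
polynomials and primes one could also exploit cancellation in
$\sum_nt_n^{i\tau}$ through the Mellin transform, but a general sequence has no
such cancellation.
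\end{remark}

\begin{remark}
The mean square over $\alpha$ is governed by the joint distribution of two orbits.
For arithmetic surfaces this can be studied with the effective theorem of
\cite{LMW}, as is done in \cite{FKR}. We avoid this route and need no
arithmeticity. We show instead that one bounded function of $\alpha$ can correlate
with only few of the functions $f(xu(\alpha t_n))$ (Proposition \ref{FEW}). The
proof combines the pigeonhole principle with Ratner's polynomial divergence of
nearby orbits \cite{R1}, and with Venkatesh's use of mixing in van der Corput's
method \cite{V}. The approximation by closed horocycles in Section \ref{HOROSEC}
is of the kind used in \cite{SU,St1}. The passage from a mean value bound to almost
all $\alpha$ along a sparse set of lengths goes back to \cite{W}; it is used for
points on closed horocycles in \cite{MS}.
\end{remark}

\section{Dynamical preliminaries}

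In this section we fix notation and derive two consequences of mixing. Implied
constants may depend on $G,\Gamma,u$ and $x$. Exponents depend only on
$G,\Gamma,u$, and $C$ denotes such an exponent, which may change from line to
line. Test functions are real valued.

We identify $G$ with its adjoint group. We use the operator norm, and the metric,
defined by the inner product attached to a Cartan involution. Transposition with
respect to the Killing form preserves this norm and sends $g$ to $g^{-1}$. Hence
$\|g^{-1}\|=\|g\|$ and $\|g^{-1}-I\|=\|g-I\|$. Also
\begin{equation}\label{LIP}
|f(zg)-f(z)|\ll\|f\|_*\|g-I\|,\qquad \|f(\,\cdot\,g)\|_*\leq\|g\|\,\|f\|_* .
\end{equation}
By the Jacobson--Morozov theorem there is a homomorphism $a:\R^+\to G$ with
$a(\lambda)u(t)=u(\lambda t)a(\lambda)$. In $\PSL(2,\R)$ we take
$a(\lambda)=\mathrm{diag}(\lambda^{1/2},\lambda^{-1/2})$. Since
$xu(\lambda t)=xa(\lambda)u(t)a(\lambda)^{-1}$, and since the hypotheses of our
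theorems are invariant under $x\mapsto xa(\lambda)$, it suffices to consider
$\alpha\in[1,2]$. (For negative $\alpha$ in Theorems \ref{BRJUNO}(i) and
\ref{REG}, conjugate $\Gamma$ and $x$ by $\mathrm{diag}(1,-1)$.)

The matrices $u(s)$ and $u(-s)gu(s)$ are polynomials in $s$ of degree at most
$D=2\dim G$, and $|s|\ll\|u(s)\|\ll(1+|s|)^D$. We use the following standard facts
about a matrix polynomial $p$ of degree at most $D$. Here $J$ is an interval,
$m_J=\sup_J\|p\|>0$ and $\lambda\geq1$.
\begin{enumerate}
\item[(P1)] On an interval of length $\lambda|J|$ containing $J$ we have
$\|p\|\ll\lambda^Dm_J$ and $\|p'\|\ll\lambda^Dm_J/|J|$.
\item[(P2)] The set $\{s\in J:\|p(s)\|\leq\eta m_J\}$ has measure
$O(\eta^{1/D}|J|)$.
\item[(P3)] If $p(0)=0$, then $m_{[0,\lambda S]}\gg\lambda\,m_{[0,S]}$.
\end{enumerate}

The space $L^2_0(X)$ has a strong spectral gap \cite[p.~285]{KS}. Hence matrix
coefficients of smooth vectors decay like a power of $\|h\|$
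\cite[\S2.4]{KM}. After the usual smoothing by convolution, this says that there
is $\kappa\in(0,1)$ such that
\begin{equation}\label{MIX}
\bigl|\av{f\cdot f(\,\cdot\,h)}\bigr|\ll\|h\|^{-\kappa}\|f\|_*^2
\qquad\text{if }\av f=0 .
\end{equation}
Put $A_Lf(z)=\frac1L\int_0^Lf(zu(s))\,ds$. Decreasing $\kappa$, we obtain from
\eqref{MIX} and \eqref{LIP}, for $L\geq1$,
\begin{equation}\label{ERG}
\|A_Lf-\av f\|_{L^2}\ll L^{-\kappa}\|f\|_*,\qquad\|A_Lf\|_*\ll L^D\|f\|_* .
\end{equation}

From now on $f$ denotes a function with $\av f=0$ and $\|f\|_*\leq1$. We also fix
a \emph{compactly supported} function $\psi$ with $\av\psi=0$, $\|\psi\|_*\leq1$
and $b=\av{\psi^2}>0$. For $\phi\in\{f,\psi\}$ we write
$\phi_h(z)=\phi(z)\phi(zh)$.

\begin{lemma}\label{ELEMMA}
There is $B\geq1$ such that for all $R\geq2$, with $L=R^B$, the function
\[
E_R(z)=\sum_{\phi\in\{f,\psi\}}\ \sup_{\|h\|\leq R}\bigl|A_L\phi_h(z)-\av{\phi_h}\bigr|
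\]
satisfies $\av{E_R}\ll R^{-1}$ and $\|E_R\|_*\ll R^{BD+1}$.
\end{lemma}

\begin{proof}
By \eqref{LIP} we have $\|\phi_h\|_*\ll R$ and $|\phi_h-\phi_{h'}|\ll R\|h-h'\|$.
The second assertion follows from \eqref{ERG}. At the cost of $O(R^{-1})$ we may
restrict $h$ to an $R^{-2}$-net, which has $O(R^C)$ elements with $C$ independent
of $B$. Then \eqref{ERG} gives $\av{E_R}\ll R^{-1}+R^{C+1}L^{-\kappa}$, and we take
$B=(C+2)/\kappa$.
\end{proof}

\begin{lemma}\label{SHEAR}
Let $h(s)=u(-s)gu(s)$, and suppose that $\|h\|\leq R$ on an interval $J$ of length
at least $L=R^B$. Then for all $z\in X$,
\[
\Bigl|\int_Jf(zu(s))f(zgu(s))\,ds\Bigr|\ll
\int_J\bigl(\|h(s)\|^{-\kappa}+E_R(zu(s))\bigr)\,ds+R^2L .
\]
\end{lemma}

\begin{proof}
The integrand on the left is $f_{h(s)}(zu(s))$. Replacing $s$ by $s+s'$ and
averaging over $s'\in[0,L]$ changes the integral by $O(L)$. By (P1),
\begin{equation}\label{SLOW}
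\|h(s)^{-1}h(s+s')-I\|\ll R^2L/|J|\qquad(s\in J,\ 0\leq s'\leq L).
\end{equation}
The integral is therefore $\int_JA_Lf_{h(s)}(zu(s))\,ds+O(R^2L)$. Now use the
definition of $E_R$ and \eqref{MIX}.
\end{proof}

\section{Dilates which correlate with a given function}

This section contains the main step of the paper. A set of real numbers will be
called separated if its points are at mutual distance at least $1$. The letter
$\Phi$ always denotes a measurable function from $[1,2]$ to $[-1,1]$.

\begin{proposition}\label{FEW}
There is $A\geq1$ with the following property. Let $0<\ve<\ve_0(x)$,
$T\geq\ve^{-A}$ and $\Delta(x,6T)\leq\ve^A$. Then, for every $\Phi$, a separated
set of numbers $\tau\in[T,2T]$ satisfying
\[
\int_1^2f(xu(\alpha\tau))\Phi(\alpha)\,d\alpha\geq\ve
\]
has at most $\ve^{-A}$ elements.
\end{proposition}

\begin{proof}
Suppose that it has more. We use the parameters
\begin{align*}
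m&=\lceil\ve^{-3}\rceil, & \Lambda&=\ve^{-A_1}, & R_1&=\Lambda^{2D+1}, & S_1&=R_1^{B+3},\\
&& M&=\lceil\ve^{-A_2}\rceil, & R_2&=M^{3D}, & S_2&=R_2^{B+3}.
\end{align*}
Here $A_1=\max(6/\kappa,\,24D(B+3))$, while $A_2$ is large in terms of $A_1$, and
$A$ is large in terms of $A_2$. For $g\in G$ put
\[
|g|_S=\sup_{0\leq s\leq S}\|u(-s)gu(s)-I\|=|g^{-1}|_S .
\]
By \eqref{LIP} and \eqref{MIX} we can fix constants $r\in(0,1)$ and $R_0$ such that
\begin{equation}\label{RCONST}
|\psi(zg)-\psi(z)|\leq\tfrac b4\ \text{ if }\|g-I\|\leq r,\qquad
|\av{\psi_h}|\leq\tfrac b4\ \text{ if }\|h\|\geq R_0 .
\end{equation}

\smallskip
\emph{Step 1: passing to a common speed.}
For some $T_0\in[T,2T]$, the interval $[T_0,(1+\ve^2)T_0]$ contains
$\gg\ve^{2-A}$ of our numbers $\tau$. We keep only these, and put
$y_\tau=xa(\tau/T_0)$ and $\varphi(t)=\Phi(t/T_0)$. Then
$f(xu(\alpha\tau))=f(y_\tau u(\alpha T_0))+O(\ve^2)$, and so
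\begin{equation}\label{CORR}
\int_{T_0}^{2T_0}f(y_\tau u(t))\varphi(t)\,dt\geq\tfrac12\ve T_0 .
\end{equation}
We have $y_\tau u(t)=xu(\lambda t)a(\lambda)$ with $\lambda=\tau/T_0$. We apply the
hypothesis on $\Delta(x,6T)$ to the non-negative function
$E_R(\,\cdot\,a(\lambda))$. By Lemma \ref{ELEMMA} this gives
\begin{equation}\label{EORBIT}
\int_0^{3T_0}E_R(y_\tau u(t))\,dt\ll T_0/R\qquad(R=R_1,R_2).
\end{equation}

Call $\tau$ and $\tau'$ \emph{linked} if $y_{\tau'}=y_\tau g$ for some $g$ with
$\|u(-s)gu(s)\|\leq R_2$ for all $s\in[0,3T_0]$. This relation is symmetric. If
$x=\Gamma g_0$, such a $g$ has the form
$a(\tau/T_0)^{-1}g_0^{-1}\gamma g_0\,a(\tau'/T_0)$ with $\gamma\in\Gamma$ and
$\|\gamma\|\ll R_2$. There are $O(R_2^C)$ possibilities for $\gamma$. If $\tau'$
and $\tau''$ are linked to $\tau$ through the same $\gamma$, then with
$\lambda=\tau''/\tau'$,
\[
\|u((\lambda-1)T_0)a(\lambda)\|=\|u(-T_0)a(\lambda)u(T_0)\|\leq R_2^2,
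\]
whence $|\tau''-\tau'|\ll R_2^2$. Thus each $\tau$ is linked to $O(R_2^C)$ others.
As $A$ is large, we can select $M$ pairwise unlinked numbers. We denote the
corresponding points by $y_1,\dots,y_M$.

\smallskip
\emph{Step 2: two orbits rarely stay together.}
For $i\neq j$, let $Z_{ij}$ be the compact set of $t\in[T_0,2T_0]$ such that
$y_ju(t)=y_iu(t)g$ for some $g$ with $|g|_{S_2}\leq r$. We claim that
\begin{equation}\label{ZBOUND}
|Z_{ij}|\ll R_2^{-1/D}T_0=M^{-3}T_0 .
\end{equation}
Given such $t$ and $g$, put $h(s)=u(t-s)gu(s-t)$, so that $y_ju(s)=y_iu(s)h(s)$ for
all $s$. Let $J\subset[0,3T_0]$ be the maximal interval containing $t$ on which
$\|h\|\leq R_2$. Then $t$ is an interior point of $J$, and $|J|\geq S_2$. Since the
two numbers are unlinked, $\sup_J\|h\|=R_2$. By (P2), we have $\|h\|\geq R_0$ on
$J$ outside a set of measure $O(R_2^{-1/D}|J|)$.

Let $t'\in Z_{ij}\cap J$ satisfy $\|h(t')\|\geq R_0$. Put $z=y_iu(t')$ and
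$L=R_2^B$. For $0\leq s\leq L$ we have, by \eqref{SLOW},
\[
\psi(zu(s)h(t'))=\psi(y_ju(t'+s))+O(R_2^{-1}).
\]
Since $t'\in Z_{ij}$, the number $\psi(y_ju(t'+s))$ is within $b/4$ of
$\psi(zu(s))$. Hence $A_L\psi_{h(t')}(z)$ and $A_L\psi_I(z)$ differ by at most
$b/4+O(R_2^{-1})$. But $\av{\psi_I}=b$ and $|\av{\psi_{h(t')}}|\leq b/4$, so that
$E_{R_2}(z)\geq b/5$. We conclude that
\[
|Z_{ij}\cap J|\ll R_2^{-1/D}|J|+\int_JE_{R_2}(y_iu(s))\,ds .
\]
The set $Z_{ij}$ can be covered by finitely many of the intervals $J$ in such a way
that no point lies in more than two of them. Summing and using \eqref{EORBIT}, we
obtain \eqref{ZBOUND}.

\smallskip
\emph{Step 3: choice of a starting time.}
Consider the functions
\[
\Psi_i(t)=f(y_iu(t))\varphi(t)-\tfrac14\ve-\ve^{-3}E_{R_1}(y_iu(t))\leq1 .
\]
By \eqref{CORR} and \eqref{EORBIT}, $\int_{T_0}^{2T_0}\Psi_i\geq\ve T_0/5$. Let
$P_i$ be the set of $t\in[T_0,2T_0]$ such that $\int_t^{t'}\Psi_i\geq0$ for all
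$t'\in[t,2T_0]$. By Riesz's rising sun lemma, the integral of $\Psi_i$ over each
complementary interval of $P_i$ is at most $0$. Hence $|P_i|\geq\ve T_0/5$. The
union of all the $Z_{ij}$ has measure $O(T_0/M)$. There is therefore a time
$t\leq2T_0-\Lambda^2S_2$ which lies in no $Z_{ij}$, and which lies in $P_i$ for at
least $\ve M/10$ indices $i$. For these indices put $z_i=y_iu(t)$. Then, for
\emph{all} $0<S\leq\Lambda^2S_2$,
\begin{equation}\label{ALLSCALES}
\frac1S\int_0^Sf(z_iu(s))\varphi(t+s)\,ds\geq\frac\ve4,\qquad
\frac1S\int_0^SE_{R_1}(z_iu(s))\,ds\leq\ve^3 .
\end{equation}

Letting $S\to0$ gives $E_{R_1}(z_i)<b$. The orbit of $z_i$ therefore meets the
support of $\psi$ within time $R_1^B$, and we can write $z_i=\Gamma g_i$ with
$\|g_i\|\ll S_1^D$. It follows that $|g_i^{-1}g_j|_{S_1}\ll S_1^{3D}\|g_i-g_j\|$.
We cut the space of matrices into small cubes and apply the pigeonhole principle.
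This yields a set $\II$ of indices with
\begin{equation}\label{CLUSTER}
\#\II\gg\ve MS_1^{-C},\qquad|g_i^{-1}g_j|_{S_1}\leq r/2\quad(i,j\in\II).
\end{equation}
On the other hand, $|g_i^{-1}g_j|_{S_2}>r$ for $i\neq j$, because $t\notin Z_{ij}$.

\smallskip
\emph{Step 4: the cluster cannot branch.}
By a \emph{ball of level $S$} we mean a set
$\{j\in\II:|g_i^{-1}g_j|_S\leq r\}$ with $i\in\II$. We claim that for
$S_1\leq S\leq S_2$, each ball of level $S$ is covered by fewer than $m$ balls of
level $\Lambda S$.

If not, the ball contains $m$ indices such that $|g_i^{-1}g_j|_{\Lambda S}>r$ for
any two of them. For such a pair put $h(s)=u(-s)g_i^{-1}g_ju(s)$ and
$J=[0,\Lambda^2S]$. We have $\|h\|\leq(1+r)^2\leq4$ on $[0,S]$, and so
$\|h\|\leq R_1$ on $J$, by (P1). By \eqref{CLUSTER}, the polynomial $h-h(0)$ has
norm at least $r/2$ somewhere on $[0,\Lambda S]$. Hence $\sup_J\|h\|\gg\Lambda$, by
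(P3). By (P2), $\|h\|\geq\Lambda^{1/2}$ on $J$ outside a set of measure
$O(\Lambda^{-1/(2D)}|J|)$. Lemma \ref{SHEAR} and \eqref{ALLSCALES} now give
\[
\frac1{|J|}\Bigl|\int_Jf(z_iu(s))f(z_ju(s))\,ds\Bigr|
\ll\Lambda^{-\kappa/2}+\Lambda^{-1/(2D)}+\ve^3+R_1^{-1}\ll\ve^3 .
\]
We sum the first inequality in \eqref{ALLSCALES} over the $m$ indices and apply
Cauchy's inequality. The result is
\[
\Bigl(\frac{m\ve}4\Bigr)^2\leq\frac1{|J|}\int_J\Bigl(\sum_if(z_iu(s))\Bigr)^2ds
\ll m+\ve^3m^2\ll\ve^3m^2 .
\]
This is impossible for small $\ve$, and the claim follows.

The set $\II$ is itself a ball of level $S_1$, while balls of level at least $S_2$
are single points. Applying the claim at most $1+\log S_2/\log\Lambda$ times, we
find
\[
\#\II\leq m\,S_2^{\log m/\log\Lambda}\leq m\,M^{12D(B+3)/A_1}\leq m\,M^{1/2}.
\]
Together with \eqref{CLUSTER} this gives $M^{1/2}\ll\ve^{-4}S_1^C$, which is false
when $A_2$ is large.
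\end{proof}

\section{Proof of Theorem \ref{GENERAL}}

We now combine the different dyadic ranges. For this it is convenient to remove the
slowly varying part of $f$ along the orbit. Given $S\geq1$, put
\[
\tF(t)=(f-A_Sf)(xu(t)).
\]
This function is bounded and Lipschitz, uniformly in $S$, and it has a primitive of
size $O(S)$. We say that $T$ is \emph{$(\ve,S,A)$-good} if, for every $\Phi$, every
separated set of numbers $\tau\in[T,2T]$ with
$\int_1^2\tF(\alpha\tau)\Phi(\alpha)\,d\alpha\geq\ve$ has at most $\ve^{-A}$
elements.

\begin{lemma}\label{GOOD}
There is $A'\geq2$ with the following property. If $\ve<\ve_0(x)$,
$\ve^{-A'}\leq S\leq\ve^{A'}T$ and $\Delta(x,6T)\leq\ve^{A'}$, then $T$ is
$(\ve,S,A')$-good, and
\begin{equation}\label{LOWSMALL}
\int_1^2|A_Sf(xu(\alpha\tau))|\,d\alpha\ll\ve^2\qquad(T\leq\tau\leq2T).
\end{equation}
\end{lemma}

\begin{proof}
Let $L=\ve^{-2/\kappa}$. Since $A_Sf=A_SA_Lf+O(L/S)$, the integral in
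\eqref{LOWSMALL} is
\[
\ll\frac1T\int_0^{6T}|A_Lf(xu(t))|\,dt+\frac LS\ll L^{-\kappa}+L^D\ve^{A'}+\frac LS,
\]
by \eqref{ERG}. This is $O(\ve^2)$ if $A'$ is large. The first assertion now
follows from Proposition \ref{FEW}, applied with $\ve/2$.
\end{proof}

\begin{lemma}\label{GLUE}
Let $A\geq2$, $S=N^{1/4}$ and $N^{-1/(4A)}\leq\ve\leq1$. If every $T\geq\sqrt N$ is
$(\ve,S,A)$-good, then for every separated sequence,
\[
\int_1^2\Bigl|\frac1N\sum_{n=1}^N\tF(\alpha t_n)\Bigr|\,d\alpha\ll\ve .
\]
\end{lemma}

\begin{proof}
We may assume that $N$ is large. Let $\Phi(\alpha)$ be the sign of the sum. Let
$\mathcal N$ be the set of $n\leq N$ with $t_n\geq\sqrt N$ and
$\int_1^2\tF(\alpha t_n)\Phi(\alpha)\,d\alpha\geq\ve$. The left hand side is
$O(\ve+N^{-1/2}+\#\mathcal N/N)$.

Each interval $[2^j\sqrt N,2^{j+1}\sqrt N]$ contains at most $\ve^{-A}\leq N^{1/4}$
of the numbers $t_n$, $n\in\mathcal N$. We can thus select
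$K\gg\#\mathcal N/(N^{1/4}\log N)$ of these numbers so that consecutive ratios are
at least $N$. For two of them, $\tau<\tau'$, integration by parts gives
\[
\int_1^2\tF(\alpha\tau)\tF(\alpha\tau')\,d\alpha\ll S\tau/\tau'\leq N^{-3/4}.
\]
By Cauchy's inequality $K^2\ve^2\ll K+K^2N^{-3/4}$. As $\ve^2\geq N^{-1/4}$, we get
$K\ll N^{1/4}$. Hence $\#\mathcal N\ll N^{1/2}\log N$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GENERAL}]
Put $S=N^{1/4}$ and $\ve=(N^{-1/4}+\sup_{T\geq\sqrt N}\Delta(x,T))^{1/A'}$. We may
assume $\ve<\ve_0(x)$. Lemma \ref{GOOD} applies to all $T\geq\sqrt N$. By Lemma
\ref{GLUE} and \eqref{LOWSMALL}, the left hand side of \eqref{MEANBOUND} is
$O(\ve)$. This proves \eqref{MEANBOUND} with $\delta=1/(4A')$.

If $\Delta(x,T)=O(T^{-\sigma})$, the bound is $O(N^{-2\eta_0})$ with
$2\eta_0=\delta\min(1,\sigma/2)$. Fix an integer $\ell>1/\eta_0$. By the
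Borel--Cantelli lemma, for almost all $\alpha$ the error in \eqref{POWERSAVING} is
at most $N^{-\eta_0}$ for all large $N$ of the form $k^\ell$. Between $k^\ell$ and
$(k+1)^\ell$ the average changes by $O(1/k)$. Thus \eqref{POWERSAVING} holds with
$\eta=1/\ell$.
\end{proof}

\section{Averages near closed horocycles}\label{HOROSEC}

From now on $G=\PSL(2,\R)$. If $X$ is compact, then $\Delta(x,T)=O(T^{-\sigma})$ for
all $x$ by \cite{Bu}, so that Theorems \ref{BRJUNO} and \ref{REG} follow from
Theorem \ref{GENERAL}. We therefore assume that $\Gamma$ has a cusp. In this
section we show that the hypothesis on $\Delta$ can be dropped from the first
assertion of Lemma \ref{GOOD}.

By Shimizu's lemma, distinct vectors in $V(x)$ satisfy
\begin{equation}\label{DET}
|cd'-c'd|\geq1 .
\end{equation}
Ordering the vectors by angle, we see that a convex set symmetric about the origin
contains $O(1+\text{area})$ of them. In particular $V(x)$ is discrete and bounded
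away from $0$, and
\begin{equation}\label{DYADIC}
\#\{(c,d)\text{ principal}:Y\leq1+|d|\leq2Y\}\ll1\qquad(Y\geq1).
\end{equation}
The invariant height function is $\YY(x)=\max_{V(x)}(c^2+d^2)^{-1}$. It is
continuous on $X$. Note also that $V(xu(t))=\{(c,ct+d):(c,d)\in V(x)\}$.

Str\"ombergsson \cite[Thm.~1]{Str} proved that, for $T\geq10$ and uniformly in $z$,
the error $A_T\phi(z)-\av\phi$ is bounded by a negative power of $T/\YY(za(T))$,
multiplied by the sum of the supremum norm and the fourth $L^2$ Sobolev norm of
$\phi$. Here $T/\YY(za(T))=\min_{V(z)}(c^2T^2+d^2)$. After smoothing and decreasing
$\kappa$, this gives
\begin{equation}\label{STROM}
\Delta(z,T)\ll\Bigl(\min_{(c,d)\in V(z)}(|c|T+|d|)\Bigr)^{-\kappa}.
\end{equation}

\begin{lemma}\label{MAJOR}
There is $A''\geq A'$ such that, for every $x\in X$ and $\ve<\ve_0(x)$, the
condition $\ve^{-A''}\leq S\leq\ve^{A''}T$ implies that $T$ is $(\ve,S,A'')$-good.
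\end{lemma}

\begin{proof}
By Lemma \ref{GOOD} we may assume $\Delta(x,6T)>\ve^{A'}$. By \eqref{STROM} there
is $(c,d)\in V(x)$ with $|c|T+|d|\leq Q$, where $Q=\ve^{-1-A'/\kappa}$. Put
$K=\lceil Q^4\rceil$ and $\eta=K^{-6}$. We take $A''$ so large that
$\ve^{-A''}\geq K^{30}$. Then $|c|$ is very small, and hence $|d|\gg1$.
Consequently, for any real $\beta$,
\begin{equation}\label{LINEAR}
|\{\alpha\in[1,2]:|\beta\alpha+d|\leq\eta\}|\ll\eta,
\end{equation}
because the set is empty unless $|\beta|\geq|d|/4$.

Write $x=\Gamma\sigma_j^{-1}g$, where $g$ has bottom row $(c,d)$. Let $w(t)=ct+d$,
and let $\xi(t)$ be the image of $t$ under the M\"obius map $g$. Then $\xi'=w^{-2}$,
and $|w|\leq5Q$ on $[0,5T]$. Multiplying out, we find
\[
gu(t)=u(\xi(t))\,a(w(t)^{-2})\begin{pmatrix}1&0\\c/w(t)&1\end{pmatrix}.
\]
Hence $f(xu(t))=p(\xi(t),w(t))+O(|c/w(t)|)$, where
$p(\xi,w)=f(\Gamma\sigma_j^{-1}u(\xi)a(w^{-2}))$. The function $p$ has period $1$ in
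$\xi$. Its Lipschitz constants are $O(w^2)$ in $\xi$ and $O(1)$ in $\log|w|$. Taking
Fej\'er means, we get for $0<|w|\leq5Q$
\[
p(\xi,w)=\sum_{|k|\leq K}p_k(w)e(k\xi)+O(\ve^2),\qquad e(\xi)=e^{2\pi i\xi}.
\]
Here $|p_k|\leq1$, and $p_k$ has Lipschitz constant $O(1)$ in $\log|w|$.

Let $t\in[T,4T]$ satisfy $|w(t)|\geq\eta$. On $[t,t+S]$ the function $w$ varies by
at most $|c|S\leq QS/T\leq\ve^2\eta$. In computing $A_Sf(xu(t))$ we may therefore
freeze the second argument of $p$, with an error $O(\ve^2)$. On the same interval
$\xi'$ is monotone and $\gg Q^{-2}$. By the first derivative test, the terms with
$k\neq0$ contribute $O(KQ^2/S)=O(\ve^2)$. Thus
$A_Sf(xu(t))=p_0(w(t))+O(\ve^2)$, and
\[
\tF(t)=\sum_{0<|k|\leq K}p_k(w(t))e(k\xi(t))+O(\ve^2).
\]
Define $F_{k,\tau}(\alpha)=p_k(w(\alpha\tau))e(k\xi(\alpha\tau))$ if
$|w(\alpha\tau)|\geq\eta$, and $F_{k,\tau}(\alpha)=0$ otherwise. If $\tau\in[T,2T]$
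and $\int_1^2\tF(\alpha\tau)\Phi(\alpha)\,d\alpha\geq\ve$, then by \eqref{LINEAR}
there is $0<|k|\leq K$ with
\begin{equation}\label{MODECORR}
\Bigl|\int_1^2F_{k,\tau}\,\Phi\,d\alpha\Bigr|\geq\frac\ve{4K}\geq K^{-2}.
\end{equation}

Fix $k$, and let $\tau,\tau'\in[T,2T]$ with $|\tau-\tau'|\geq K^{20}$. The phase of
$F_{k,\tau}\overline{F_{k,\tau'}}$ has derivative
\[
k\Bigl(\frac\tau{w(\alpha\tau)^2}-\frac{\tau'}{w(\alpha\tau')^2}\Bigr)
=k(\tau-\tau')\,
\frac{(d-c\alpha\sqrt{\tau\tau'})(d+c\alpha\sqrt{\tau\tau'})}
{w(\alpha\tau)^2\,w(\alpha\tau')^2}.
\]
By \eqref{LINEAR}, after removing a set of measure $O(\eta)$ we may assume that all
four linear factors have modulus at least $\eta$. The derivative is then
$\gg K^{20}\eta^2Q^{-4}\geq K^7$ in modulus. The remaining set splits into $O(1)$
intervals on which the derivative is monotone, and on these the amplitude has total
variation $O(\log K)$. The first derivative test gives
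$\int_1^2F_{k,\tau}\overline{F_{k,\tau'}}\,d\alpha\ll K^{-6}$.

Suppose that $\nu$ numbers $\tau$, at mutual distance at least $K^{20}$, satisfy
\eqref{MODECORR} with the same $k$. Cauchy's inequality gives
$\nu^2K^{-4}\ll\nu+\nu^2K^{-6}$, so that $\nu\ll K^4$. Summing over $k$, we see that
a separated set has $O(K^{25})$ elements. This is at most $\ve^{-A''}$.
\end{proof}

Combining this with Lemma \ref{GLUE}, for $\ve=N^{-1/(4A'')}$, we obtain an estimate
which is valid for every orbit.

\begin{corollary}\label{THICK}
For every $x\in X$ and every separated sequence, with $S=N^{1/4}$,
\[
\int_1^2\Bigl|\frac1N\sum_{n=1}^N(f-A_Sf)(xu(\alpha t_n))\Bigr|\,d\alpha
\ll N^{-1/(4A'')}.
\]
\end{corollary}

\section{Proof of Theorems \ref{BRJUNO}(i) and \ref{REG}}

Fix $\theta>1$, and let $N$ run through the numbers $N_i=\lfloor\theta^i\rfloor$. As
before, $S=N^{1/4}$. It suffices to show that, for almost all $\alpha\in[1,2]$,
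\begin{equation}\label{GOAL}
\frac1N\sum_{n=1}^N|A_Sf(xu(\alpha t_n))|\to0 .
\end{equation}
Indeed, the bound in Corollary \ref{THICK} is summable over $i$. Hence \eqref{GOAL}
implies that $\frac1N\sum_{n\leq N}f(xu(\alpha t_n))\to0$ along $(N_i)$, for almost
all $\alpha$. We then let $\theta$ decrease to $1$ through a sequence, and let $f$
run through a countable family which determines weak convergence.

Fix an integer $H\geq1$, and assume $S\geq2H^2$. By \eqref{STROM} we have
$A_Sf(xu(t))\ll H^{-\kappa}$, unless some $(c,d)\in V(x)$ satisfies
\begin{equation}\label{BAD}
|c|\leq H/S,\qquad|ct+d|\leq H .
\end{equation}
Let $U_N(\alpha)$ be the proportion of $n\leq N$ for which \eqref{BAD} holds at
$t=\alpha t_n$ with a principal vector. Define $W_N(\alpha)$ in the same way with
non-principal vectors. Since $H$ is arbitrary, we need only show that $U_N$ and
$W_N$ tend to zero almost everywhere.

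Let $\tau>0$ and $|d|\geq2H$. The set of $\alpha\in[1,2]$ with
$|c\alpha\tau+d|\leq H$ is empty unless $|d|\leq4|c|\tau$, and in that case its
measure is at most
\begin{equation}\label{ALPHAMEAS}
\frac{2H}{|c|\tau}\leq\frac{8H}{|d|}.
\end{equation}

A non-principal vector in \eqref{BAD} has $|d|>1/|c|\geq2H$. Consider those with
$Y/2<|c|\leq Y$ and $|d|\leq4|c|\tau$. If there are any, then $1<|cd|\leq4Y^2\tau$,
and so their number is $O(Y^2\tau)$. By \eqref{ALPHAMEAS} they exclude a set of
$\alpha$ of measure $O(HY)$. Summing over $Y=2^{-j}H/S$, $j\geq0$, we get
\[
\int_1^2W_N\,d\alpha\ll H^2N^{-1/4}.
\]
This is summable over $i$, so $W_N\to0$ almost everywhere.

\begin{proof}[Proof of Theorem \ref{BRJUNO}(i)]
By \eqref{ALPHAMEAS}, a principal vector contributes $O(H/(1+|d|))$ to
$\int_1^2U_N\,d\alpha$. It contributes only if $N\leq(H/|c|)^4$, that is, for
$O_\theta(\log(2H/|c|))$ values of $i$. Hence
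\[
\sum_i\int_1^2U_{N_i}\,d\alpha\ll_{\theta,H}\BB(x)<\infty,
\]
and $U_N\to0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{REG}]
By \eqref{DYADIC} and \eqref{ALPHAMEAS}, the principal vectors with $|d|>N$
contribute $O(H/N)$ to $\int_1^2U_N\,d\alpha$, which is summable over $i$. Since $x$
is not periodic and $V(x)$ is discrete, the vectors with $|c|\leq H/S$ satisfy
$|d|\geq d_N$, where $d_N\to\infty$. For each of them, \eqref{BAD} confines $t_n$ to
an interval of the form $[T,(1+O(H/|d|))T]$. By \eqref{REGULAR} and \eqref{DYADIC},
the principal vectors with $|d|\leq N$ therefore contribute
$O((H/d_N)^\sigma+N^{-\sigma}\log N)$ to $U_N(\alpha)$, for every $\alpha$. This
tends to zero.
\end{proof}

\section{Escape of mass}

In this final section we construct the counterexamples, and then specialize to the
modular group. A vector $(c,-q)\in V(x)$ with small $c$ keeps the orbit in a cusp
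for a time of order $1/c$, centred at $q/c$. A run of consecutive integers falls
into this excursion for a set of $\alpha$ of measure about $1/q$. There is room for
about $\log(1/c)$ runs, each much longer than all the earlier ones together.

\begin{proof}[Proof of Theorem \ref{BRJUNO}(ii)]
Reversing time if necessary, we may assume that the sum defining $\BB(x)$ diverges
when restricted to vectors $(c,-q)$ with $c,q>0$. By \eqref{DYADIC}, it still
diverges if we discard those with $\log(1/c)\leq\sqrt q$. We order the remaining
vectors by the size of $q$.

Let $(c,-q)$ and $(c',-q')$ be consecutive. Since $c'q\leq c'q'\leq1$, the
inequality \eqref{DET} forces $q'>1/c$. Hence $1/c'>\exp(c^{-1/2})$. After
discarding finitely many vectors we thus have
\begin{equation}\label{SPARSE}
q\geq1,\qquad c'\leq c^2,\qquad\sum\frac{\log(1/c)}q=\infty .
\end{equation}

We start with $t_1=1$ and extend the sequence in stages $j=2,3,\dots$. At the
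beginning of stage $j$ we put $\beta=\log j$. We also skip to a vector for which
$c<(10j)^{-8}$, the number $c^{-1/4}$ exceeds the current length of the sequence,
and $q/(cj)$ exceeds its last term. For the current vector put
\[
\omega=\frac1{10jq},\qquad k=\Bigl\lfloor\frac{\log(1/c)}{4\log(j+1)}\Bigr\rfloor .
\]
We perform the following operation $k$ times, and then pass to the next vector. If
the sequence has length $\ell$, append the first $j\ell$ integers of the interval
\begin{equation}\label{BLOCK}
\bigl[\,(q/c)e^{-\beta},\ (q/c)e^{-\beta+\omega}\bigr),
\end{equation}
and replace $\beta$ by $\beta-\omega$. The stage ends as soon as $\beta<-\log j$.
This happens after finitely many steps, because $\sum k\omega=\infty$ by
\eqref{SPARSE}.

We check that the construction is possible. While a vector is in use, the length of
the sequence is at most $c^{-1/4}(j+1)^k\leq c^{-1/2}$, and
$c^{-1/2}\leq(c')^{-1/4}$ for the next vector. The interval \eqref{BLOCK} has length
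at least $1/(10j^2c)>c^{-1/2}+1$, so it contains enough integers. The intervals
belonging to one vector are adjacent and increasing, and lie in $[q/(cj),2jq/c]$.
By \eqref{SPARSE}, those of the next vector lie further to the right. The sequence
is therefore strictly increasing.

Now let $\alpha>0$, and let $j$ be so large that $1/j\leq\alpha\leq j$. One of the
operations in stage $j$ has $\beta-\omega\leq\log\alpha\leq\beta$. Every integer $t$
appended in that operation satisfies $e^{-\omega}\leq c\alpha t/q\leq e^\omega$.
Hence $|c\alpha t-q|\leq2q\omega=1/(5j)$, and so $\YY(xu(\alpha t))\geq j^2$.
Immediately after the operation, these integers form a proportion $j/(j+1)$ of the
sequence. As $\YY$ is bounded on compact sets, letting $j\to\infty$ completes the
proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MODULAR}]
Let $(c_0,d_0)$ be the bottom row of $g$. Then $V(x)$ consists of the vectors
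\[
(c,d)=\Bigl(c_0(q\xi-p),\ -\frac q{c_0}+d_0(q\xi-p)\Bigr),\qquad\gcd(p,q)=1,\quad q\geq0 .
\]
For $|c|\leq1$ and $q$ large we have $|d|\asymp q$ and
$|cd|=q|q\xi-p|\,(1+O(1/q))$. By \eqref{DYADIC}, the principal vectors with
$|cd|\geq1/4$ make a finite contribution to $\BB(x)$. By Legendre's theorem, all but
finitely many of the others come from convergents $p_j/q_j$, and then
$1/|c|\asymp q_{j+1}$. Conversely, if $j$ is large and $q_{j+1}\geq5q_j$, then
$p_j/q_j$ gives a principal vector with $|cd|<1/4$. The indices with $q_{j+1}<5q_j$
make a finite contribution to $\sum_jq_j^{-1}\log q_{j+1}$. Hence $\BB(x)<\infty$ if
and only if $\xi$ is a Brjuno number, and Theorem \ref{BRJUNO} applies.
\end{proof}

\end{document}
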